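\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\ve{\varepsilon}
\def\ra{\rightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\Large\bf
Perron Exponents and the Second Gap\\ for Minimal Cones in High Dimensions
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

On a minimal hypercone $C\subset\R^{n+2}$ with second fundamental form $A$ the scalar
curvature is $-|A|^2$. The conformal Laplacian, its weighted versions in Lohkamp's
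work [Lo], and the Jacobi operator therefore all have the form $\Delta+c\,|A|^2$ with a
constant $c>0$. The distinguished positive solution, called the \emph{Perron solution}
in [Lo], is $\psi(\omega)\,r^{\alpha_c}$. Here $\psi$ is the first eigenfunction of
$-\Delta-cS$ on the link $M^n=C\cap S^{n+1}$, and $S=|A_M|^2$. If $\mu_c$ is the first
eigenvalue, then $\alpha_c$ is the larger root of
\[ \alpha\,(\alpha+n-1)=\mu_c , \]
provided the roots are real. (Our $n$ is the dimension of the link, one less than in [Lo].)

The exponent $\alpha_c$ is the number that an induction over tangent cones passes back
to the hypersurface. In [Lo] it governs the conformal geometry near the singular set.
For $c=1$ it governs how fast neighbouring area minimizers separate, and thereby the
range of dimensions in which generic regularity is known [CMSW]. Lohkamp confines
$\alpha_c$ to an interval by a compactness argument. We ask \emph{which values actually
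occur}.

The model case, singled out in sec.~4 of [Lo], is a regular cone for which $S$ is
constant. Then $\mu_c=-cS$, and the question becomes Chern's problem on the possible
values of $S$. If $S\le n$, then $M$ is an equator, or $S=n$ and $M$ is a Clifford
hypersurface, the link of a quadratic cone [Si], [CDK], [La]. The \emph{second gap
conjecture} of Peng and Terng [PT] says that
\[ S>n \quad\Longrightarrow\quad S\ge 2n , \]
which is the value on Cartan's cubic hypersurfaces. In general dimension Peng and Terng
obtained $n+\frac1{12n}$, Yang and Cheng [YC] obtained $\frac43n$, and Suh and Yang [SY]
obtained $\frac{10}{7}n$. The last is the best bound we know of, unless one also assumes
that $\tr A^3$ is constant [CWY]. These proofs rest on local identities for higher
derivatives of $A$. Our main result ties the gap to a global quantity, the first nonzero
eigenvalue $\lambda_1(M)$ of the Laplacian.\\

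\noindent{\bf Theorem 1}\quad\emph{For every $\delta>0$ there is an $n_0$ with the
following property. If $n\ge n_0$ and $M^n\subset S^{n+1}$ is a closed embedded minimal
hypersurface with constant $S>n$, then}
\[ S\ \ge\ n+\lambda_1(M)-\delta\, n . \]

Choi and Wang [CW] proved $\lambda_1\ge n/2$ for all closed embedded minimal
hypersurfaces of $S^{n+1}$. In a recent preprint R.~Chen [Ch] proves Yau's conjecture
$\lambda_1=n$ for those of constant scalar curvature, that is, of constant $S$. Thus the
second gap conjecture holds asymptotically for embedded hypersurfaces:\\

\noindent{\bf Corollary 1}\quad\emph{Under the assumptions of Theorem 1 we have
$S\ge(\frac32-\delta)\,n$ by {\rm[CW]}, and}
\[ S\ \ge\ (2-\delta)\,n \qquad\text{\emph{by} [Ch].} \]

Quadratic cones have $\alpha_c=-c+O(1/n)$. The next exponent is about twice as large.\\

\noindent{\bf Corollary 2}\quad\emph{Let $n\ge n_0(\delta)$ and let $C$ be a regular
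minimal hypercone with constant $S$ that is neither flat nor quadratic. If $\alpha_c$ is
real, then $\alpha_c\le-(\frac32-\delta)\,c$, and by {\rm[Ch]} even
$\alpha_c\le-(2-\delta)\,c$.}\\

Next we drop the assumption that $S$ is constant and admit singular links. We call a
two-sided minimal immersion $M^n\ra S^{n+1}$ \emph{admissible} if it has finite area and
there are compactly supported Lipschitz functions $0\le\eta_k\le1$ with $\eta_k\ra1$
pointwise and $\int|\nabla\eta_k|^4\ra0$. Closed two-sided immersions are admissible. So
is the regular part of the link of any area minimizing boundary cone, since its singular
set has codimension at least $7$. We write $\E$ for the average over $M$. The inequality
$\tr A^4\le S^2$ always holds. If $\tr A^4$ is much smaller, the curvature is spread over
many directions, and then \emph{all} the higher gaps appear.\\

\noindent{\bf Theorem 2}\quad\emph{For all $K,\delta>0$ there is an $\ve>0$, independent
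of $n$, such that every admissible $M^n$ with
\[ \E\,S^2\le K\,n^2,\qquad \E\,\tr A^4\le\ve\,n^2 \]
satisfies $\dist(S/n,\Z)\le\delta$ outside a subset of relative measure at most
$\delta$.}\\

For regular cones the integer is a degree, and it determines the density $\Theta$ and all
Perron exponents.\\

\noindent{\bf Theorem 3}\quad\emph{For all $K,\delta>0$ there is an $\ve>0$ with the
following property. Let $M^n\subset S^{n+1}$ be closed, embedded and minimal, with
$S\le Kn$ and with all principal curvatures at most $\ve\sqrt n$ in absolute value. Then
there is an integer $g\ge1$ such that, for all $c\in[0,1]$,}
\[ \E\,\big|S/n-(g-1)\big|^2\le\delta,\qquad |\Theta-\sqrt g\,|\le\delta,\qquad
   |\alpha_c+c\,(g-1)|\le\delta . \]

The Clifford hypersurfaces with two large factors have $g=2$. The hypersurfaces of [FKM]
with two large multiplicities have $g=4$. The assumption on $\tr A^4$ in Theorem 2 cannot
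be omitted. On the link of the product of the Simons cone in $\R^8$ with $\R^{n-6}$, the
law of $S/n$ tends to that of $6/|y|^2$ for a standard Gaussian $y\in\R^7$, while
$\E S^2/n^2$ stays bounded.\\

We outline the proof of Theorem 1. Instead of zooming in at a singular point we let
$n\ra\infty$ and rescale the sphere to radius $\sqrt n$. As in [IW], minimal hypersurfaces
then resemble self-shrinkers in Gaussian space. We regard $A$ as a matrix of functions in
the ambient coordinates. By Simons' identity it is an eigenfunction with eigenvalue
$S-n$, up to an error of bounded trace norm. If this eigenvalue lies below $\lambda_1$, we
show in turn:
\begin{enumerate}
\item $A$ has almost bounded rank.
\item The normal of $M$ almost lies in a fixed subspace of bounded dimension.
\item The trace of $A$ over that subspace is almost zero. Thus $M$ behaves like a
cylinder over a cone, which is incompatible with constant curvature.
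\end{enumerate}
The main point is the passage from the first statement to the second. It is a general
fact about Gaussian space, Proposition \ref{conc}. It uses a decomposition of polynomials
in the manner of De and Servedio [DS], cf.\ also [HMP]. The third step imitates the fact,
used by Colding and Minicozzi [CM], that the mean curvature of a self-shrinker is an
eigenfunction of its stability operator. Theorem 2 combines the argument of the
almost-Schur lemma of De Lellis and Topping [DT] with the lowering of eigenvalues by
differentiation. Nearly integral eigenvalues were found in a related setting by Bertrand
and Fathi [BF].

These results have limits. They do not prove the exact inequality $S\ge2n$, the number
$n_0$ is not effective, and they do not remove any singularities. The preprint [Ch] is
used only for the constant $2$ in the two corollaries.

\section{Rescaled links and their tubes}

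From now on $M$ lies in the sphere of radius $\sqrt n$, and $A$, $\Delta$, $\nabla$ refer
to this scale. We put
\[ s=|A|^2=S/n,\qquad \lambda=\lambda_1/n . \]
Let $x$ be the position vector and $\nu$ the unit normal. We regard $A$ as a symmetric
$(n+2)\times(n+2)$ matrix that annihilates $x$ and $\nu$, and we let $\Delta$ act
entrywise on vectors and matrices. For matrices, $|\cdot|$, $|\cdot|_{op}$ and
$|\cdot|_1$ are the Hilbert--Schmidt, operator and trace norms. The norms $\|\cdot\|_p$
refer to probability measures, and $\|\cdot\|=\|\cdot\|_2$.

Let $e_i$ be an orthonormal frame that is parallel at the point under consideration. The
ambient derivative $D$ satisfies
\begin{equation}\label{frame}
 D_i\nu=-Ae_i,\qquad D_ie_j=A_{ij}\,\nu-\tfrac1n\,\delta_{ij}\,x .
\end{equation}
Minimality and the equations of Gauss and Codazzi give
\begin{equation}\label{basic}
\begin{gathered}
 \Delta x=-x,\qquad \Delta\nu=-s\,\nu,\qquad \Ric=(1-\tfrac1n)\,I-A^2,\\
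 \dv A=0,\qquad \dv(A^2)=\tfrac12\nabla s .
\end{gathered}
\end{equation}
Simons' identity reads $\sum_kA_{ij;kk}=(1-s)A_{ij}$. We write
$a\odot b=a\otimes b+b\otimes a$.

\begin{lemma}\label{ident}
Let $M$ be closed and $s$ constant. Then the following hold.
\begin{enumerate}
\item[(i)] $-\Delta A-(s-1)A=2A^3-2(\tr A^3)\,\nu\otimes\nu
           +\frac2n\,A+\frac{2s}{n}\,x\odot\nu$.
\item[(ii)] If $s\ne1$, then $\E A=0$.
\item[(iii)] If $P$ is a constant orthogonal projection of rank $r$ and $Q=I-P$, then
$\E|Px|^2\le r$ and $\E\langle A^2,Q\rangle=s\,\E|Q\nu|^2$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\quad By \eqref{frame},
\[ D_kA=\sum_{i,j}A_{ij;k}\,e_i\otimes e_j+(A^2e_k)\odot\nu-\tfrac1n\,(Ae_k)\odot x . \]
Apply $D_k$ again and sum over $k$. The divergences of $A$ and $A^2$ vanish, so the three
terms contribute
\[ (1-s)A,\qquad \big((\tr A^3)\,\nu-\tfrac sn\,x\big)\odot\nu-2A^3,\qquad
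   -\tfrac1n\,(s\,\nu\odot x+2A) . \]
This proves (i).

For (ii) note that $\langle\nabla x_a,\nabla\nu_b\rangle=-A_{ab}$. By \eqref{basic}, the
average of this function equals both $\E\,x_a\nu_b$ and $s\,\E\,x_a\nu_b$, so it vanishes.
(This orthogonality is well known, cf.\ [Pe].)

For (iii) integrate the two identities
\[ \tfrac12\Delta|Px|^2=\sum_i|Pe_i|^2-|Px|^2,\qquad
   \tfrac12\Delta|Q\nu|^2=\langle A^2,Q\rangle-s\,|Q\nu|^2 . \qquad\Box \]

Now let $M$ be closed and embedded, with principal curvatures $\kappa_i$. It is connected
by Frankel's theorem, and it separates the sphere. Put $T=\sqrt n\,\tan(t/\sqrt n)$. The
normal exponential map
\[ \Psi(x,t)=\cos(t/\sqrt n)\,x+\sqrt n\,\sin(t/\sqrt n)\,\nu \]
has the Jacobian $J$, and the parallel hypersurfaces have the principal curvatures
$\kappa_i(t)$, given by
\begin{equation}\label{tube}
 J=\cos^n(t/\sqrt n)\prod_i(1-T\kappa_i),\qquad
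 \kappa_i(t)=\frac{\kappa_i+T/n}{1-T\kappa_i} .
\end{equation}
Under $\Psi$ the uniform probability measure of the sphere pulls back to $a\,J\,dt$ times
the probability measure of $M$. Here $a=\Theta\,(2\pi)^{-1/2}(1+o(1))$ as $n\ra\infty$,
and $\Theta\ge1$ is the density of the cone over $M$.

The next lemma is a case of Howard's rolling theorem [Ho]. We include the short proof.

\begin{lemma}\label{roll}
Suppose $|\kappa_i|\le\kappa$ on $M$, and define $\rho$ by
$\sqrt n\,\tan(\rho/\sqrt n)=1/\kappa$. Then $\Psi$ is an embedding on
$M\times(-\rho,\rho)$, and there $t$ is the signed distance to $M$.
\end{lemma}

\noindent{\bf Proof}\quad $\Psi$ is a local diffeomorphism for $|t|<\rho$. Let $t_0$ be
maximal such that $\Psi$ is injective for $|t|<t_0$, and suppose $t_0<\rho$. Then two
distinct points with $|t|=t_0$ have the same image. Near them, the images of
$\{|t|<t_0\}$ are two disjoint smooth domains that touch. At such a point the sum of the
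divergences of the two outer unit normals is nonnegative.

On the other hand $\sum_i\kappa_i(t)$ is strictly increasing in $t$ and vanishes at $t=0$.
Hence both divergences are negative, a contradiction. The last assertion holds because a
shortest geodesic to $M$ meets $M$ perpendicularly. \hfill$\Box$

\section{Functions on Gaussian space with tight Hessians}

In this section $\E$ refers to the standard Gaussian measure on $\R^N$. All objects are
sequences indexed by $n$, with $N=N_n$ arbitrary, and we suppress the index. In sections
3--6 all limits in $n$ are taken along a fixed free ultrafilter.

We use the following standard facts [NP]. The $d$-th Wiener chaos consists of the Hermite
polynomials $I_d(k)$, where $k$ is a symmetric $d$-tensor, and $\|I_d(k)\|^2=d!\,|k|^2$.
Products are given by
\[ I_p(k)\,I_q(l)=\sum_j j!\binom pj\binom qj\,I_{p+q-2j}(k\,\tilde\otimes_j\,l), \]
where $\tilde\otimes_j$ is the symmetrized contraction of $j$ indices. On polynomials of
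degree at most $d$, also vector valued ones, all norms $\|\cdot\|_p$ with $2\le p<\infty$
are equivalent, with constants that depend only on $d$ and $p$.

\begin{definition}
An $L^2$-bounded sequence $z$ in the $d$-th chaos, $d\ge1$, is \emph{primitive} if
$\lim\E[z\,p\,q]=0$ for all $L^2$-bounded sequences of polynomials $p,q$ of degrees at
most $i$ and $d-i$, where $1\le i\le d-1$. For $d=1$ there is no condition.
\end{definition}

\begin{lemma}\label{dec}
Let $p$ be an $L^2$-bounded sequence of polynomials of degree at most $D$, and let
$\ve>0$. Then there are primitive sequences $z^1,\dots,z^m$ and a polynomial $\Phi$ on
$\R^m$, independent of $n$, such that $\Phi(z)$ has degree at most $D$ and
$\lim\|p-\Phi(z)\|\le\ve$.
\end{lemma}

\noindent{\bf Proof}\quad Let $V_d$ be the space of $L^2$-bounded sequences of polynomials
of degree at most $d$, modulo null sequences, with the inner product $\lim\E[pq]$. This is
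an ultraproduct of Hilbert spaces, hence a Hilbert space. By the equivalence of norms,
multiplication $V_i\times V_j\ra V_{i+j}$ is continuous.

Let $W_d\subset V_d$ be the closed span of $V_{d-1}$ and of the products
$V_i\cdot V_{d-i}$, $1\le i\le d-1$. An element orthogonal to $W_d$ is represented by a
sequence in the $d$-th chaos, and that sequence is primitive. By induction on $d$, the
monomials in primitive sequences of total degree at most $d$ span a dense subspace of
$V_d$. \hfill$\Box$

\begin{lemma}\label{prim}
Let $z$ be primitive of degree $d\ge2$ and let $e$ be a sequence of unit vectors. Then
$\partial_ez\ra0$ and $|\nabla^2z|_{op}\ra0$ in every $L^p$, $p<\infty$.
\end{lemma}

\noindent{\bf Proof}\quad Write $z=I_d(k)$. For $1\le i\le d-1$ let $\|k\|_{(i)}$ be the
norm of $k$ as an operator from $i$-tensors to $(d-i)$-tensors. It is attained on
symmetric unit tensors $a,b$, and
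\[ \E\,[\,z\,I_i(a)\,I_{d-i}(b)\,]=d!\,\langle k,a\otimes b\rangle . \]
Hence $\|k\|_{(i)}\ra0$. Since $\partial_ez=d\,I_{d-1}(k(e,\cdot))$, the first claim
follows.

For the second claim we use the contraction estimate of [NPR]. We have
$\nabla^2z=d(d-1)\,I_{d-2}(k)$ with two free indices. By the product formula, the kernels
of the matrix $(\nabla^2z)^2$ are multiples of partial symmetrizations of the contractions
$k\otimes_ik$, $1\le i\le d-1$. These satisfy $|k\otimes_ik|\le\|k\|_{(i)}|k|\ra0$. So
$(\nabla^2z)^2\ra0$ in every $L^p$, and $|\nabla^2z|_{op}^2\le|(\nabla^2z)^2|$.
\hfill$\Box$

\begin{definition}
A sequence $X$ of matrix fields on probability spaces is \emph{tight} if for every
$\eta>0$ we can write $X=X'+X''$ with $\lim\big\|\,|X'|_1\big\|<\infty$ and
$\lim\|X''\|\le\eta$.
\end{definition}

A tight Hessian has almost bounded rank at most points, but its range may vary from point
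to point. The following result shows that the gradient is nevertheless confined to one
subspace.

\begin{proposition}\label{conc}
Let $F$ be bounded in the Gaussian Sobolev space $W^{2,2}$, and suppose that $\nabla^2F$
is tight. Then for every $\ve>0$ there is a sequence of constant orthogonal projections
$P$ of bounded rank with
\[ \lim\|(I-P)\nabla F\|\le\ve . \]
\end{proposition}

\noindent{\bf Proof}\quad First let $z$ be primitive of degree $d\ge2$, and let $\psi$ be
an $L^2$-bounded sequence of polynomials of bounded degree. We claim that
\begin{equation}\label{orth}
 \lim\E\,[\,\psi\,\langle\nabla F,\nabla z\rangle\,]=0 .
\end{equation}
The components of $\nabla z$ lie in the chaos of order $d-1$. Gaussian integration by
parts therefore gives
\[ \E\,[\,\psi\,\langle\nabla^2F,\nabla^2z\rangle\,]
   =(d-1)\,\E\,[\,\psi\,\langle\nabla F,\nabla z\rangle\,]
    -\E\,[\,\nabla^2z(\nabla F,\nabla\psi)\,] . \]
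The last term tends to zero by Lemma \ref{prim} and H\"older's inequality. If
$\nabla^2F=X'+X''$, the left side is at most
\[ \big\|\,|X'|_1\big\|\cdot\big\|\psi\,|\nabla^2z|_{op}\big\|
   +\|X''\|\cdot\|\psi\,\nabla^2z\| \]
in absolute value. The first product tends to zero, and tightness makes the second as
small as we like. This proves \eqref{orth}.

Let $F_D$ be the projection of $F$ to the polynomials of degree at most $D$. The chaos
expansion gives $\|\nabla F-\nabla F_D\|^2\le\|\nabla^2F\|^2/D$. Moreover
$\|\nabla p\|^2\le D\|p\|^2$ for polynomials $p$ of degree at most $D$. By Lemma \ref{dec}
we thus find primitive sequences $z^a$ and a polynomial $\Phi$ with
$\lim\|\nabla F-\nabla\Phi(z)\|\le\ve$. Write
\[ \nabla\Phi(z)=w+v,\qquad w=\sum_{\deg z^a=1}\Phi_a(z)\,\nabla z^a,\qquad
   v=\sum_{\deg z^a\ge2}\Phi_a(z)\,\nabla z^a . \]
Let $P$ be the projection onto the span of the constant vectors $\nabla z^a$ with
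$\deg z^a=1$, and put $Q=I-P$. Then $Qw=0$, and $Pv\ra0$ in $L^2$ by Lemma \ref{prim}.
Together with \eqref{orth} this gives
\[ \lim\E\langle Q\nabla F,\,w+v\rangle=\lim\E\langle\nabla F,\,v-Pv\rangle=0 . \]
Hence $\lim\|Q\nabla F\|^2\le\ve\,\lim\|Q\nabla F\|$. \hfill$\Box$

\section{The second gap}

Suppose that Theorem 1 fails for some $\delta>0$. Then there is a sequence of closed
embedded minimal hypersurfaces with $n\ra\infty$ and constant $s$ such that
\begin{equation}\label{hyp}
 0<m:=s-1\le\lambda-\delta .
\end{equation}
The coordinate functions show that $\lambda\le1$. Hence $s\le2$ and
$|\kappa_i|\le\sqrt2$. By Lemma \ref{ident}(i),
\begin{equation}\label{G}
 (-\Delta-m)A=G_0+G_1,\qquad G_0=2A^3-2(\tr A^3)\,\nu\otimes\nu ,
\end{equation}
where $|G_0|_1\le4s^{3/2}\le12$ and $|G_1|=O(n^{-1/2})$ at every point.

\begin{lemma}\label{tight}
We have
\[ \lim_{\tau\ra0}\ \lim_n\ \E\sum_{|\kappa_i|\le\tau}\kappa_i^2=0 . \]
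\end{lemma}

\noindent{\bf Proof}\quad For every $L>0$ the heat semigroup of $M$ gives
\[ A=\int_0^Le^{mt}e^{t\Delta}G_0\,dt
     +\Big(\int_0^Le^{mt}e^{t\Delta}G_1\,dt+e^{mL}e^{L\Delta}A\Big)=:A'+A'' . \]
The operator $e^{t\Delta}$ takes averages with respect to probability measures, so
$|A'|_1\le12\,Le^L$ everywhere. Since $\E A=0$ by Lemma \ref{ident}(ii), the inequality
\eqref{hyp} yields $\lim\|A''\|\le\sqrt2\,e^{-\delta L}$.

Let $A_\tau$ be the part of $A$ that belongs to the eigenvalues $|\kappa_i|\le\tau$. Then
\[ |A_\tau|^2=\langle A_\tau,A\rangle\le\tau\,|A'|_1+\sqrt2\,|A''| . \]
Average this, and let first $n\ra\infty$, then $\tau\ra0$, then $L\ra\infty$.
\hfill$\Box$

\begin{proposition}\label{normal}
For every $\ve>0$ there is a sequence of constant orthogonal projections $P$ of bounded
rank with $\lim\E\,|(I-P)\nu|^2\le\ve$.
\end{proposition}

\noindent{\bf Proof}\quad For large $n$, Lemma \ref{roll} applies on the tube
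$|t|\le\frac12$, and there $|T\kappa_i|\le\frac34$. Since $\tr A=0$, we have
\begin{equation}\label{logJ}
 \log J=n\log\cos(t/\sqrt n)+\sum_i\big(\log(1-T\kappa_i)+T\kappa_i\big).
\end{equation}
So $J$ lies between two positive absolute constants on this tube. The same is true of the
factor $a$, because $\Theta\ge1$ and the tube has measure at most $1$. Hence the spherical
measure on the tube is uniformly comparable to the product of $dt$ with the probability
measure of $M$.

Fix a smooth function $\chi$ with $\chi'=1$ on $[-\frac14,\frac14]$ and $\chi'=0$ outside
$(-\frac12,\frac12)$. Then $f=\chi(t)$ is a smooth function on the sphere. Its Hessian is
$\chi''\,\nabla t\otimes\nabla t+\chi'\,\nabla^2t$. The eigenvalues of $\nabla^2t$ are $0$
and the numbers $-\kappa_i(t)$, and by \eqref{tube}
\[ |\kappa_i(t)|\le4|\kappa_i|+4/n . \]
In particular $\nabla f$ and $\nabla^2f$ are uniformly bounded. At most $2/\tau^2$ indices
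have $|\kappa_i|>\tau$. Their contribution to $\nabla^2f$, together with the term of rank
one, has trace norm at most $C(\tau)$. The square of the Hilbert--Schmidt norm of the
remainder is at most $C\sum_{|\kappa_i|\le\tau}\kappa_i^2+C/n$. By Lemma \ref{tight},
$\nabla^2f$ is tight.

Put $F(y)=f(\xi)$ on $\R^{n+2}$, where $\xi=\sqrt n\,y/|y|$. Then
\[ \nabla F=\frac{\sqrt n}{|y|}\,\nabla f,\qquad
   \nabla^2F=\frac n{|y|^2}\,\Big(\nabla^2f-\frac1n\,\xi\odot\nabla f\Big) . \]
Under the Gaussian measure, $\xi$ is uniformly distributed and independent of $|y|$, and
$n/|y|^2\ra1$ in $L^2$. Thus $F$ satisfies the assumptions of Proposition \ref{conc}.
For $|t|\le\frac14$ we have $\nabla f=\nu+O(n^{-1/2})$, where $\nu$ is taken at the foot
point. By the comparison of measures,
\[ \lim\E_M|(I-P)\nu|^2\le C\,\lim\|(I-P)\nabla F\|^2 \]
with an absolute constant $C$, and the claim follows. \hfill$\Box$\\

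We now show that the normal cannot be concentrated in this way.

\begin{proposition}\label{spread}
Let $P$ be a sequence of constant orthogonal projections of bounded rank. Put $Q=I-P$ and
$b=\lim\E|Q\nu|^2$. Then
\[ 1-b\le\sqrt2\,\big(12/\delta+3\big)\sqrt b . \]
\end{proposition}

\noindent{\bf Proof}\quad Consider the functions
\[ h=\langle A,P\rangle,\qquad u=\langle Px,\nu\rangle . \]
By Lemma \ref{ident}(iii), $\|u\|$ is bounded and
$\lim\E\langle A^2,Q\rangle=b\,\lim s$.

\emph{Step 1: $h$ is small.} Pair \eqref{G} with $P=I-Q$. Since $\tr G_0=0$ and $|P|$ is
bounded, we get
\[ (-\Delta-m)\,h=-2\langle A^3,Q\rangle+2(\tr A^3)\,|Q\nu|^2+o(1) . \]
We have $|\langle A^3,Q\rangle|\le\sqrt s\,\langle A^2,Q\rangle$ and
$0\le\langle A^2,Q\rangle\le s$. So the $L^2$-norm of the right side is at most
$4s^{3/2}\sqrt b+o(1)$. As $\E h=0$, the inequality \eqref{hyp} gives
\[ \lim\|h\|\le12\sqrt b/\delta . \]

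\emph{Step 2: $h+u$ is small.} Let $Y$ be the component of $P\nu$ tangent to $M$. It is
also the tangential component of $-Q\nu$, so $|Y|\le|Q\nu|$. By \eqref{frame},
\[ \nabla_iY_j=-(AP)_{ij}+|P\nu|^2A_{ij}-\tfrac un\,\delta_{ij}
              =(AQ)_{ij}-|Q\nu|^2A_{ij}-\tfrac un\,\delta_{ij} . \]
The first expression shows that $\dv Y=-(h+u)$. The second shows that
$\|\nabla Y\|\le2\sqrt{sb}+o(1)$. Bochner's formula and $\Ric\le I$ give
\[ \E(\dv Y)^2=\E\Big[\sum_{i,j}\nabla_iY_j\,\nabla_jY_i+\Ric(Y,Y)\Big]
   \le(4s+1)\,b+o(1) . \]
Thus $\lim\|h+u\|\le3\sqrt b$.

\emph{Step 3: $u$ is not small.} The tangential component $Z$ of $Px$ satisfies
\[ \nabla_iZ_j=P_{ij}+u\,A_{ij}-\tfrac1n|Px|^2\,\delta_{ij} . \]
Since $s$ is constant, $A^2$ is divergence free. Hence
\[ 0=\E\langle A^2,\nabla Z\rangle
    =\E\langle A^2,P\rangle+\E\,[\,u\,\tr A^3\,]-\tfrac sn\,\E|Px|^2 . \]
The first term on the right is $s(1-b)+o(1)$ and the last one tends to zero. As
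$|\tr A^3|\le s^{3/2}$, we conclude that $1-b\le\sqrt2\,\lim\|u\|$. Steps 1 and 2 now
finish the proof. \hfill$\Box$\\

\noindent{\bf Proof of Theorem 1 and its corollaries}\quad Proposition \ref{normal} makes
$b$ arbitrarily small, and Proposition \ref{spread} bounds it away from zero. This
contradiction proves Theorem 1. Corollary 1 follows by inserting the cited bounds for
$\lambda_1$. In Corollary 2 we have $S>n$, and $|\alpha_c|\,(n-1-|\alpha_c|)=cS$ gives
$\alpha_c\le-cS/n$. \hfill$\Box$

\begin{remark}
The Clifford hypersurfaces escape the argument through Lemma \ref{ident}(ii): for them
$\E A\ne0$. Embeddedness was used only for the function $f$ in Proposition \ref{normal}
and for the lower bounds on $\lambda_1$.
\end{remark}

\section{Integrality on singular links}

To prove Theorem 2 we consider a sequence of admissible hypersurfaces, rescaled as before,
with
\[ \E\,s^2\le K,\qquad \E\,\tr A^4\ra0 . \]
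The laws of $s$ have a weak limit, and it suffices to show that this limit is supported
in $\Z$. If $n$ stays bounded, then $\E s^2\le n\,\E\tr A^4\ra0$ and we are done. So let
$n\ra\infty$. We put $\sigma=\big\|\,|A|_{op}\big\|_4$. Then $\sigma\ra0$, and we may
assume $\sigma\le1$.

Let $\Delta$ be the Friedrichs Laplacian, with form domain $W$, and let
$R=(1-\Delta)^{-1}$. The cut-off functions $\eta_k$ show that every smooth $f\in L^4$ with
$\nabla f\in L^2$ lies in $W$. In particular $1$ and the components of $\nu$ lie in $W$.
Thus $R$ is a symmetric Markov operator. It is a contraction on every $L^p$, and
\[ \E\,[f\,Rg]=\int f(x)\,g(y)\,d\pi(x,y) \]
for a symmetric probability measure $\pi$ on $M\times M$. Functions may take values in any
Euclidean space. No constant will depend on its dimension.

\begin{lemma}\label{boch}
If $g$ is smooth and $|g|,|\Delta g|\le B$, then $\|\nabla g\|_4+\|\nabla^2g\|_2\le CB$
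with an absolute constant $C$.
\end{lemma}

\noindent{\bf Proof}\quad Take $\eta=\eta_k$ with $\|\nabla\eta\|_4\le1$. Put
$X=\|\eta\nabla g\|_4$ and $Y=\|\eta^2\nabla^2g\|_2$. Integrating $\eta^4|\nabla g|^4$ by
parts gives
\[ X^4\le B(B+2Y)X^2+4BX^3 . \]
Bochner's formula with the weight $\eta^4$, together with $\Ric\ge-A^2$, gives
\[ Y^2\le B^2+\sigma^2X^2+4X(B+Y) . \]
The second inequality implies $Y\le C(B+X)$, and then the first implies $X\le CB$. Now let
$k\ra\infty$. \hfill$\Box$

\begin{definition}
A real number $\ell$ is a \emph{limit eigenvalue} if for every $\ve>0$ there is a
uniformly bounded sequence of smooth functions $f$ with $\|f\|=1$ and
$\lim\|(\Delta+\ell)Rf\|\le\ve$. The uniform bound may depend on $\ve$.
\end{definition}

By the spectral theorem no negative number is a limit eigenvalue. Note also that
$(\Delta+\ell)R=(1+\ell)R-1$.

\begin{proposition}\label{lower}
If $\ell>0$ is a limit eigenvalue, then so is $\ell-1$. Consequently all limit eigenvalues
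are integers.
\end{proposition}

\noindent{\bf Proof}\quad Let $f$ be as in the definition. Put $g=(1+\ell)^2R^2f$ and
$e=(\Delta+\ell)g$. Then $g$ and $\Delta g$ are uniformly bounded, and
\[ \lim\big(\|g-f\|+\|e\|+\|\nabla e\|\big)\le C_\ell\,\ve . \]
Regard $v=\nabla g$ as a function with values in the ambient space, tensored with the
target of $g$. By Lemma \ref{boch} and \eqref{frame}, $v$ is bounded in $L^4$ and lies in
$W$. Also $\lim\|v\|^2=\ell+O(\ve)$. From \eqref{frame} and \eqref{basic} we compute
\[ \Delta v=\nabla\Delta g+(1-\tfrac2n)\,v-2A^2v+2\dv(Av)\,\nu-\tfrac2n\,(\Delta g)\,x . \]
Test this with a smooth $w\in W\cap L^4$. The terms produced by the cut-off functions tend
to zero, because $\|\nabla\eta_k\|_4\ra0$. Integrating the divergence term by parts, we
obtain
\begin{multline*}
 \big|\,\E\,[\,(\ell-1)\langle v,w\rangle-\langle\nabla v,\nabla w\rangle\,]\,\big|\\
 \le\big(\|\nabla e\|+o(1)\big)\|w\|+2\sigma\,\|v\|_4\|\nabla w\|
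    +4\sigma^2\|v\|_4\|w\|_4 .
\end{multline*}
Choose $w=R\phi$, where $\phi=(\ell R-1)v=(\Delta+\ell-1)Rv$. Then $w$ is bounded in $W$
and in $L^4$, we have $\|w\|\le\|\phi\|$, and the left side equals $\|\phi\|^2$. Since
$\sigma\ra0$, it follows that $\lim\|\phi\|\le C_\ell\,\ve$.

Finally replace $v$ by the bounded function $v\,(1+|v|^2/L^2)^{-1/2}$. This changes $v$ by
at most $\|v\|_4^2/L$ in $L^2$. Choose $L$ large and normalize. As $\ve$ was arbitrary,
$\ell-1$ is a limit eigenvalue. A non-integral $\ell>0$ would therefore lead to a negative
limit eigenvalue. \hfill$\Box$

\begin{proposition}\label{supp}
Every point $\ell$ in the support of the limit law of $s$ is a limit eigenvalue.
\end{proposition}

\noindent{\bf Proof}\quad Put $\beta=\arctan s$ and $g=R\beta$. Then $g$ and
$\Delta g=R\beta-\beta$ are uniformly bounded. As in [DT], the identity
$\nabla s=2\dv(A^2)$ gives
\begin{equation}\label{schur}
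 \E\,[\,s\,\Delta g\,]=2\,\E\langle A^2,\nabla^2g\rangle .
\end{equation}
Here the cut-off terms are at most $C\,\|s\|_2\|\nabla g\|_4\|\nabla\eta_k\|_4$, and they
disappear as $k\ra\infty$. The right side of \eqref{schur} tends to zero by Lemma
\ref{boch}. The left side equals
\[ -\tfrac12\int\big(s(x)-s(y)\big)\big(\beta(x)-\beta(y)\big)\,d\pi . \]
Since $\E s^2\le K$, we conclude that $s(x)-s(y)\ra0$ in $\pi$-probability.

Let $\theta:\R\ra[0,1]$ be smooth, with $\theta(\ell)=1$ and with support in
$(\ell-\ve,\ell+\ve)$. Put $f=\theta(s)\,\nu$. Then $\lim\|f\|>0$. By \eqref{basic} we
have $\nu=R((1+s)\nu)$, and therefore
\[ \|R((1+s)f)-f\|_1\le\int|\theta(s(y))-\theta(s(x))|\,(1+s(y))\,d\pi\ \ra\ 0 . \]
The functions on the left are uniformly bounded, so the convergence also holds in $L^2$.
As $|s-\ell|\le\ve$ wherever $f\ne0$, we get
\[ \|(1+\ell)Rf-f\|\le\ve\,\|f\|+o(1) . \]
Thus $f/\|f\|$ has the required properties. \hfill$\Box$\\

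Propositions \ref{lower} and \ref{supp} together prove Theorem 2.

\section{Perron solutions on regular cones}

It remains to prove Theorem 3. Consider a sequence of closed embedded minimal
hypersurfaces, rescaled as before, with $s\le K$ and $\kappa:=\max|\kappa_i|\ra0$. We have
to find an integer $g$ for which the three errors in Theorem 3 tend to zero. If $n$ stays
bounded, then eventually $S<n$, so $M$ is an equator and $g=1$. Hence let $n\ra\infty$.
We may then assume $\Ric\ge\frac12$.\\

\emph{Curvature.} Solve $\Delta f=s-\E s$. Bochner's formula gives
$\|\nabla^2f\|\le\|\Delta f\|$. Applying \eqref{schur} to $f$, we obtain
\[ \|s-\E s\|\le2\,\|A^2\|\le2\kappa\sqrt K\ra0 . \]
By Theorem 2 there is an integer $g\ge1$ with $s\ra g-1$ in $L^2$.\\

\emph{Density.} The radius $\rho$ in Lemma \ref{roll} tends to infinity. By \eqref{logJ},
\[ J-e^{-(1+s)t^2/2}\ra0 \]
uniformly on $M$ and for $t$ in bounded sets. The normal geodesics cover the sphere before
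they reach their first focal points. On these segments the inequality of arithmetic and
geometric means gives $J\le\cos^n(t/\sqrt n)\le e^{-t^2/2}$. We estimate the volume of the
sphere from below by the embedded tube and from above by these segments. Dominated
convergence then yields
\[ 1=a\,\Big(\int_\R e^{-g\,t^2/2}\,dt+o(1)\Big)=a\,\big(\sqrt{2\pi/g}+o(1)\big). \]
Since $a=\Theta\,(2\pi)^{-1/2}(1+o(1))$, this means $\Theta\ra\sqrt g$.\\

\emph{Exponents.} The first eigenvalue of $-\Delta-cs$ on the rescaled link is $\mu_c/n$.
The test function $1$ shows that it is at most $-c\,\E s$. For the opposite bound let
$\|\psi\|=1$. As $\Ric\ge\frac12$, the Bakry--\'Emery inequality [BE] states that
$\E\,[\psi^2\log\psi^2]\le4\,\E|\nabla\psi|^2$. By Jensen's inequality,
\[ 4c\,\E\,[s\,\psi^2]\le\E\,[\psi^2\log\psi^2]+\log\E\,e^{4cs} . \]
Consequently
\[ -\tfrac14\log\E\,e^{4cs}\ \le\ \mu_c/n\ \le\ -c\,\E s . \]
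Since $s$ is bounded and converges to $g-1$ in $L^2$, both bounds tend to $-c\,(g-1)$,
uniformly for $c\in[0,1]$. Thus the equation $\alpha(\alpha+n-1)=\mu_c$ has real roots for
large $n$, and the larger one satisfies $\alpha_c\ra-c\,(g-1)$. \hfill$\Box$

\end{document}
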